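\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}

\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Sym}{Sym}

\title[Negativity of exceptional loci]{Negativity of exceptional loci in higher dimensions and perverse coherent sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

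\begin{abstract}
We extend Mumford's negativity theorem from surfaces to smooth varieties of any dimension,
and the Grauert-Artin contraction criterion to arbitrary curves on such varieties.
We deduce Kawamata-Viehweg vanishing for the top direct image in every characteristic.
We also construct a Noetherian category of perverse coherent sheaves, and a stability condition on the null category
with proper supports, for every projective crepant resolution of an affine $3$-fold and every flopping contraction of a smooth
$4$-fold over an affine base in characteristic $0$. No tilting generator is needed.
\end{abstract}

\maketitle

\tableofcontents

14E15, 14E30, 14F08, 14F17.

%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

The aim of this paper is to find the higher dimensional form of the negative definiteness of exceptional curves,
and to apply it to contractions and to their derived categories.
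The base field $k$ is algebraically closed of arbitrary characteristic.

On a smooth surface, an effective divisor $Z \ne 0$ which is contracted to a point satisfies $(Z^2) < 0$ by Mumford \cite{Mumford}.
Conversely, a connected negative definite configuration can be contracted by Grauert \cite{Grauert} and Artin \cite{Artin}.
In dimension $3$ the normal bundle no longer decides the question, since a curve with normal bundle $\cO(1) \oplus \cO(-3)$
may or may not be contractible (\cite{Laufer}).
Necessary conditions on normal bundles were found by Laufer \cite{Laufer}, Nakayama \cite{Nakayama} and Ando \cite{Ando},
and Jim\'enez \cite{Jimenez} gave a criterion for smooth curves.
For rational curves of canonical degree $0$, the non-commutative (NC) deformation algebras of
Donovan-Wemyss \cite{DW} and Kawamata \cite{Kawamata} led to a conjectural criterion (\cite{BW})
and to the classification of smooth single-curve $3$-fold flops (\cite{BW2}).

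\vskip 1pc

We show that the numerical theory does survive, provided that one considers all subschemes supported on the curve.
For a proper subscheme $Z$ of dimension at most $1$ in a smooth variety $Y$ of dimension $n$, we put
\[
e(\cO_Z) = \chi(\cO_Z) + \frac 12 (K_Y \cdot Z).
\]
This is equal to $-(Z^2)/2$ for a divisor on a surface.
The main theorem says that $e(\cO_Z) > 0$ whenever $Z$ is supported on a $1$-dimensional fiber of a projective generically finite morphism
(Theorem~\ref{curve}).
There is a corresponding inequality for fibers of any dimension (Theorem~\ref{negativity}).
Nothing is assumed about $K_Y$, the singularities of $Z$, or those of the image.
The proof uses the Frobenius morphism, also when $k = \mathbf{C}$.
The idea of isolating the top Chern character by a Frobenius limit is borrowed from local algebra (Dutta \cite{Dutta}, Roberts \cite{Roberts}).

\vskip 1pc

We give three applications.
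The first is the vanishing $R^mf_*(\omega_Y \otimes N) = 0$ in every characteristic, where $f$ is projective and generically finite with fibers of
dimension at most $m$, $m \ge 1$, and $N$ is relatively nef (Theorem~\ref{vanishing}).

The second is a contraction criterion (Theorem~\ref{criterion}).
A connected proper curve $C \subset Y$, which may be singular, reducible and of any genus, can be contracted to a point of an algebraic space
if and only if there is an $\epsilon > 0$ such that
\[
e(\cO_Z) \ge \epsilon (\deg Z)^{n/(n-1)}
\]
for all subschemes $Z$ supported on $C$.
For $n = 2$ this is negative definiteness.

\vskip 1pc

The third application concerns perverse coherent sheaves.
They were defined by Bridgeland \cite{Bridgeland} and Van den Bergh \cite{VdBergh} for fibers of dimension at most $1$.
For larger fibers, the NC deformation theory in \cite{Kawamata} starts from a tilting generator.
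Toda and Uehara \cite{TU} constructed one for $2$-dimensional fibers under an additional vanishing hypothesis,
but there is none in general, even for crepant resolutions of $3$-folds (Dao \cite{Dao}).
We assume only that $-K_Y$ is relatively nef, that $R^1f_*\cO_Y = 0$, and that the exceptional locus has dimension at most $2$.
We then construct a Noetherian category $\Perv(Y/X)$ in which $\cO_Y$ is projective, and a Bridgeland stability condition on
the properly supported objects annihilated by $Rf_*$ (Theorems~\ref{perverse} and \ref{stability}).

Two-step tilts for $2$-dimensional fibers were considered by Fiorot \cite{Fiorot}, and the localization property of $Rf_*$ for such fibers
was proved by Shen and Sun \cite{SS}.
The passage from a slope tilt to an orthogonal subcategory follows Bayer-Lahoz-Macr\`i-Stellari \cite{BLMS}.
The new point is that the negativity theorem controls the slopes of all thickenings of the fiber, however non-reduced.
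This part was motivated by the conjectural derived equivalence for flops with $2$-dimensional fibers.
We do not prove that conjecture, and we do not construct the moduli spaces of perverse point sheaves.

%%%%%%%%%%%%%%%%%%%%%%
\section{Negativity of exceptional curves}

Varieties are irreducible.
Throughout the paper $Y$ is a smooth quasi-projective variety of dimension $n \ge 2$.
A morphism $f: Y \to X$ is {\em generically finite} if its image has dimension $n$.

Let $F$ be a coherent sheaf on $Y$ whose support is proper and of dimension at most $1$, and let $[F]$ be its $1$-cycle.
We define
\begin{equation}\label{def e}
e(F) = \chi(F) + \frac 12 (K_Y \cdot [F]) = \frac 12 (\chi(F) + \chi(F \otimes \omega_Y)).
\end{equation}
This number is additive in exact sequences and belongs to $\frac 12 \mathbf{Z}$.

\begin{Lem}\label{Frobenius}
Assume that $k$ has characteristic $p > 0$.
Let $q$ be a power of $p$, and let $\phi_q: Y \to Y$ be the absolute Frobenius morphism given by the $q$-th power.
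Then
\[
\chi(\phi_q^*F) = q^n e(F) - \frac 12 q^{n-1} (K_Y \cdot [F]).
\]
\end{Lem}

\begin{proof}
The morphism $\phi_q$ is flat, and the local ring of $Y$ at the generic point of a curve is regular of dimension $n-1$.
Hence $[\phi_q^*F] = q^{n-1}[F]$.
It remains to prove that $e(\phi_q^*F) = q^ne(F)$.

Let $\bar Y$ be a projective closure of $Y$, possibly singular.
The support $S$ of $F$ is closed in $\bar Y$ and lies in the smooth locus.
Thus $F$ has a finite locally free resolution $E_{\bullet}$ on $\bar Y$.
We use the Riemann-Roch theorem with localized Chern characters (\cite{Fulton}~\S\S 18.1--18.3).
The class $\gamma = \ch_S^{\bar Y}(E_{\bullet}) \cap [\bar Y] \in A_*(S)_{\mathbf{Q}}$ can be calculated on $Y$,
its $1$-dimensional part is $[F]$, and $\chi(F) = \deg (\text{td}(T_Y) \cap \gamma)$.
Therefore the $0$-dimensional part of $\gamma$ has degree $e(F)$.
Pushing forward to $\bar Y$, we obtain
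\[
e(F) = \deg (\ch_n(E_{\bullet}) \cap [\bar Y]).
\]
The Frobenius pull-back of $E_{\bullet}$ is a resolution of $\phi_q^*F$, because the Frobenius morphism is flat near $S$ and
$E_{\bullet}$ is locally split exact outside $S$.
An invertible sheaf pulls back to its $q$-th power.
By the splitting principle, $\ch_n$ is multiplied by $q^n$.
\end{proof}

\begin{Thm}\label{curve}
Let $f: Y \to X$ be a projective generically finite morphism to a variety, and let $x \in X$ be a closed point such that
$\dim f^{-1}(x) \le 1$.
Then $e(\cO_Z) > 0$ for every non-empty closed subscheme $Z \subset Y$ whose support is contained in $f^{-1}(x)$.
\end{Thm}

\begin{proof}
We replace $X$ by an affine neighborhood $\Spec(R)$ of $x$ in the image of $f$.
We may thus assume that $f$ is surjective and that all fibers have dimension at most $1$.

We first assume that $k$ has characteristic $p > 0$.
Let $I$ be the ideal sheaf of $Z$, and let $I^{[q]}$ be the ideal generated by the $q$-th powers of its local sections.
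We put $\cO_q = \phi_q^*\cO_Z = \cO_Y/I^{[q]}$.
By Lemma~\ref{Frobenius},
\begin{equation}\label{limit}
e(\cO_Z) = \lim_{q \to \infty} \frac{h^0(\cO_q) - h^1(\cO_q)}{q^n}.
\end{equation}

We bound $h^1$ from above.
The finitely generated $R$-module $M = H^1(Y,\cO_Y)$ has support of dimension at most $n-1$, because $f$ is generically finite.
Since $H^2(Y,I^{[q]}) = 0$, the map $M \to H^1(\cO_q)$ is surjective.
Let $\mathfrak a$ be a power of the maximal ideal of $x$ such that $\mathfrak a\cO_Y \subset I$, and let it be generated by $g$ elements.
Then $\mathfrak a^{gq}$ annihilates $\cO_q$.
Hence
\[
h^1(\cO_q) \le \dim_k M/\mathfrak a^{gq}M = O(q^{n-1}).
\]

We bound $h^0$ from below.
We take a closed point $y \in Z$, a projective closure $\bar Y \subset \mathbf{P}^N$, and algebraically independent elements
$t_1,\dots,t_n \in R$.
We write $t_i = g_i/g_0$ on $\bar Y$, where the $g_i$ are homogeneous forms of the same degree $\delta > 0$ and $g_0(y) \ne 0$.
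If $P \ne 0$ is a polynomial of degree $d$, then $g_0^dP(t_1,\dots,t_n)$ defines an effective divisor on $\bar Y$ of degree
$cd$, where $c = \delta \deg \bar Y$.
Its multiplicity at $y$ is at most $cd$.
Since $I^{[q]} \subset \mathfrak m_y^q$, the polynomials of degree less than $q/c$ map injectively to $H^0(\cO_q)$.
Therefore
\[
h^0(\cO_q) \ge \frac{q^n}{n!\,c^n}.
\]
Now (\ref{limit}) gives $e(\cO_Z) \ge 1/(n!\,c^n) > 0$.

\vskip 1pc

If $k$ has characteristic $0$, then we take a model of $(f,x,Z)$ over a finitely generated subring of $k$.
After localizing this ring, we may assume that $Z$ is flat and proper over it, and that every geometric fiber of the model
satisfies the hypotheses of the theorem.
The Euler characteristics in (\ref{def e}) are the same for all these fibers.
A closed fiber has positive characteristic, so that the first case applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%
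\section{Fibers of higher dimension and a vanishing theorem}

Let $f: Y \to X$ be a projective generically finite morphism to a variety, and let $L$ be an $f$-ample invertible sheaf.
We fix an integer $m \ge 1$.
For a coherent sheaf $F$ of dimension at most $m$ supported on finitely many closed fibers, we write
\begin{equation}\label{Hilbert}
\chi(F \otimes L^t) = a(F) \frac{t^m}{m!} + b(F) \frac{t^{m-1}}{(m-1)!} + \cdots.
\end{equation}
Let $[F]$ be the $m$-cycle of $F$.
For any invertible sheaf $N$, we have
\begin{equation}\label{twist}
b(F \otimes N) = b(F) + (N \cdot L^{m-1} \cdot [F]).
\end{equation}
We define
\[
\kappa(F) = (K_Y \cdot L^{m-1} \cdot [F]), \qquad e(F) = b(F) + \frac 12 \kappa(F).
\]
This agrees with (\ref{def e}) when $m = 1$.

\begin{Thm}\label{negativity}
Assume that $\dim f^{-1}(x) = m$ for a closed point $x \in X$.
Then $e(\cO_Z) > 0$ for every closed subscheme $Z \subset Y$ of dimension $m$ whose support is contained in $f^{-1}(x)$.
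In particular, $b(\cO_Z) > 0$ if $-K_Y$ is $f$-nef.
\end{Thm}

\begin{proof}
We use induction on $m$. The case $m = 1$ is Theorem~\ref{curve}.
Let $m \ge 2$, so that $n \ge 3$.
We may assume that $X$ is affine and that sections of some power $L^l$ embed $Y$ in a projective space.
A general hyperplane section $H$ is smooth and irreducible by Bertini's theorem, and $f \vert_H$ is generically finite.
It contains no component of $f^{-1}(x)$ and no associated point of $Z$.
Thus both $H \cap f^{-1}(x)$ and $Z' = Z \cap H$ have dimension $m-1$, and
\[
\chi(\cO_{Z'} \otimes L^t) = \chi(\cO_Z \otimes L^t) - \chi(\cO_Z \otimes L^{t-l}).
\]
Let $a,b,\kappa,e$ be the invariants of $Z \subset Y$, and let $b',\kappa',e'$ be those of $Z' \subset H$.
The above formula and the adjunction formula give
\[
b' = lb - \frac 12 l^2a, \qquad \kappa' = l\kappa + l^2a.
\]
Hence $le = e' > 0$.
\end{proof}

The next lemma converts a non-zero top cohomology group into a numerical inequality.
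For a sheaf $Q$ of pure dimension $m$, we put $Q^{\vee} = \mathcal{E}xt^{n-m}(Q,\omega_Y)$.

\begin{Lem}\label{duality}
Assume that all fibers of $f$ have dimension at most $m$, and let $F$ be a coherent sheaf such that $R^mf_*F \ne 0$.
Then there are a non-zero quotient $Q$ of $F$ of pure dimension $m$ and a closed subscheme $Z \subset Y$,
both supported on one closed fiber, such that
\[
[\cO_Z] = [Q], \qquad b(Q) + b(\cO_Z) \le 0.
\]
\end{Lem}

\begin{proof}
The functor $R^mf_*$ is right exact.
Hence there is a closed point $x$ such that $G = F/\mathfrak m_xF$ satisfies $H^m(G) \ne 0$.
The scheme theoretic fiber $D$ over $x$ is then projective of dimension $m$, and its dualizing sheaf is
$\omega_D = \mathcal{E}xt^{n-m}(\cO_D,\omega_Y)$.
By duality there is a non-zero homomorphism $G \to \omega_D$.
Its image $Q$ has pure dimension $m$.

The inclusion $Q \subset \omega_D$ is a global section of $\mathcal{H}om(Q,\omega_D) = Q^{\vee}$.
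It generates a subsheaf $\cO_Z \subset Q^{\vee}$.
By Matlis duality, this subsheaf coincides with $Q^{\vee}$ at the generic points of the support of $Q$.
Thus $[\cO_Z] = [Q^{\vee}] = [Q]$ and $b(\cO_Z) \le b(Q^{\vee})$.

Since $Q$ is pure, $\mathcal{E}xt^{n-i}(Q,\omega_Y)$ has dimension at most $i-1$ for $i < m$ (\cite{HL}~Proposition 1.1.6).
By Serre duality,
\[
\chi(Q \otimes L^{-t}) = \sum_{i=0}^m (-1)^i \chi(\mathcal{E}xt^{n-i}(Q,\omega_Y) \otimes L^t).
\]
The terms with $i < m$ do not contribute to the coefficient of $t^{m-1}$.
Therefore $b(Q^{\vee}) = - b(Q)$.
\end{proof}

In characteristic $0$ the following is a part of the Kawamata-Viehweg vanishing theorem.

\begin{Thm}\label{vanishing}
Let $f: Y \to X$ be a projective generically finite morphism from a smooth variety in any characteristic,
whose fibers have dimension at most $m$, where $m \ge 1$.
Then $R^mf_*(\omega_Y \otimes N) = 0$ for every $f$-nef invertible sheaf $N$.
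\end{Thm}

\begin{proof}
Otherwise we take $Q$ and $Z$ as in Lemma~\ref{duality}.
We have $Q = \cO_W \otimes \omega_Y \otimes N$ for a subscheme $W$ such that $[\cO_W] = [\cO_Z]$.
By (\ref{twist}) and Theorem~\ref{negativity},
\[
0 \ge b(Q) + b(\cO_Z) \ge b(\cO_W) + \kappa(\cO_W) + b(\cO_Z) = e(\cO_W) + e(\cO_Z) > 0,
\]
a contradiction.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%
\section{A numerical criterion for contracting curves}

Let $C \subset Y$ be a connected reduced proper curve.
We say that $C$ is {\em contractible} if there is a proper birational morphism $f: Y \to X$ to a separated algebraic space of finite type
over $k$, with a point $x \in X$, such that $f^{-1}(x) = C$ as sets and $f$ is an isomorphism over $X \setminus \{x\}$.

We use the following case of Artin's theorem (\cite{Artin}~Theorems 3.1 and 6.2).
Let $D \subset Y$ be a closed subscheme with support $C$ and ideal sheaf $I$.
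Then $C$ is contractible provided that
\begin{equation}\label{Artin}
H^1(D, G \otimes \Sym^j(I/I^2)) = 0 \quad \text{for every coherent $G$ and all $j \gg 0$}.
\end{equation}
The problem is to find such a subscheme $D$, which is non-reduced in general.
We obtain it by minimizing an Euler characteristic.

We fix a very ample invertible sheaf $L$ on $Y$.
We write $\deg F = (L \cdot [F])$ for a sheaf $F$ supported on $C$, and $\deg Z = \deg \cO_Z$.
Let
\[
c_0 = h^0(C,\omega_C \otimes L^2) + 2.
\]

\begin{Thm}\label{criterion}
The following are equivalent, where $Z$ runs over all closed subschemes of $Y$ whose support is contained in $C$.

(1) $C$ is contractible.

(2) There is an $\epsilon > 0$ such that $e(\cO_Z) \ge \epsilon (\deg Z)^{n/(n-1)}$ for all $Z$.

(3) The integers $\chi(\cO_Z) - c_0 \deg Z$ are bounded from below.
\end{Thm}

\begin{proof}
We note that $\vert e(\cO_Z) - \chi(\cO_Z) \vert$ is bounded by a constant multiple of $\deg Z$.
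Thus (2) implies (3).

\vskip 1pc

We prove that (1) implies (2).
We replace $X$ by an affine \'etale neighborhood of $x$, and $Y$ by the component of its pull-back which contains $C$.
This does not change the subschemes supported on $C$.
Then $L$ is ample and $f$ is projective and generically finite.

Let $I$ be the image of $H^0(Y,L^{-1}) \otimes L \to \cO_Y$.
Its zero set is $C$, because $L^{-1}$ is globally generated outside $C$ and all of its sections vanish along $C$.
The sheaf $I \otimes L^{-1}$ is globally generated.
Let $D$ be the subscheme defined by $I$.
We take positive integers $c_1,c_2$ such that
\[
H^1(D, L^{c_1}) = 0, \qquad \deg (\cO_Y/I^j) \le c_2j^{n-1} \quad \text{for all } j \ge 0.
\]
The second inequality is the Hilbert-Samuel bound at the generic points of $C$.

Let $d = \deg Z$ and $G_i = I^i\cO_Z/I^{i+1}\cO_Z$.
Then $G_i \otimes L^{-i}$ is a globally generated $\cO_D$-module.
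Hence $H^1(G_i \otimes L^{c_1-i}) = 0$, and $\chi(G_i) \ge (i - c_1) \deg G_i$.
For any $j \ge 0$ we obtain
\[
\chi(\cO_Z) \ge j \sum_{i \ge j} \deg G_i - c_1d \ge j(d - c_2j^{n-1}) - c_1d.
\]
We take $j = \lfloor (d/2c_2)^{1/(n-1)} \rfloor$, so that $\chi(\cO_Z) \ge jd/2 - c_1d$.
This proves (2) for all $Z$ such that $d \ge d_0$, where $d_0$ is a constant.
If $0 < d < d_0$, then $e(\cO_Z) \ge 1/2$ by Theorem~\ref{curve}.
If $d = 0$, then $e(\cO_Z)$ is the length of $Z$.
Therefore (2) holds for all $Z$ after decreasing $\epsilon$.

\vskip 1pc

We prove that (3) implies (1).
Let $D$ be a subscheme which attains the minimum in (3), and let $I$ be its ideal sheaf.
If $Q$ is a quotient of $I$ supported on $C$, then the kernel of $I \to Q$ defines a subscheme $Z$ with an exact sequence
$0 \to Q \to \cO_Z \to \cO_D \to 0$.
The minimality gives
\begin{equation}\label{quotients}
\chi(Q) \ge c_0 \deg Q.
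\end{equation}

If a component $C_i$ of $C$ were not contained in $D$, then the image $Q$ of $I \to \cO_{C_i}$ would satisfy
$\chi(Q) \le 1$ and $\deg Q \ge 1$, contrary to (\ref{quotients}).
Thus the support of $D$ is $C$.

Let $E = I \otimes \cO_C = (I/I^2) \vert_C$.
The image $Q$ of a non-zero homomorphism $E \to \omega_C \otimes L^2$ would satisfy $\chi(Q) \le h^0(Q) < c_0$ and $\deg Q \ge 1$,
again contrary to (\ref{quotients}).
Hence $H^1(E \otimes L^{-2}) = 0$ by duality.
So $E \otimes L^{-1}$ is $0$-regular in the sense of Castelnuovo-Mumford, and is globally generated.
It follows that the tautological sheaf on $\mathbf{P}(E)$ is ample.
The same is true on $\mathbf{P}(I/I^2)$, which has the same reduced scheme.

For a coherent sheaf $G$ on $D$, the graded module $\bigoplus_j G \otimes \Sym^j(I/I^2)$ defines a coherent sheaf $\tilde G$ on
$\mathbf{P}(I/I^2)$.
For $j \gg 0$, the derived direct image of $\tilde G(j)$ on $D$ is $G \otimes \Sym^j(I/I^2)$.
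Thus (\ref{Artin}) follows from Serre's vanishing theorem.
\end{proof}

\begin{Rem}
(1) The exponent in (2) is optimal.
For $Z$ defined by the $j$-th power of the ideal of $C$, the number $\deg Z$ has order $j^{n-1}$, while $e(\cO_Z) = O(j^n)$.

(2) Strict positivity alone is not sufficient when $n \ge 3$.
Let $Y$ be the product of $\mathbf{A}^1$ and the minimal resolution of an $A_1$ singularity, and let $C$ be one of the exceptional rational curves.
Then Theorem~\ref{curve} applies, but $C$ moves and is not contractible in the above sense.

(3) The hypothesis on the dimension of the fiber in Theorem~\ref{curve} is necessary.
A curve $Z$ of degree $d$ in the exceptional plane of the blowup of $\mathbf{A}^3$ at a point has $e(\cO_Z) = d(1-d)/2$.
\end{Rem}

%%%%%%%%%%%%%%%%%%%%%%
\section{Perverse coherent sheaves without tilting generators}

In this section $f: Y \to X = \Spec(R)$ is a projective birational morphism to a normal affine variety such that:
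\begin{itemize}
\item $-K_Y$ is $f$-nef,
\item the exceptional locus of $f$ has dimension at most $2$,
\item $R^1f_*\cO_Y = 0$.
\end{itemize}
The last condition follows from the first in characteristic $0$.
The second holds for all $3$-folds and for all small contractions of $4$-folds.

We fix an ample invertible sheaf $L$ and use (\ref{Hilbert}) with $m = 2$.
Thus an object $E \in D^b(\coh(Y))$ with proper support has a Hilbert polynomial
\[
\chi(E \otimes L^t) = \frac 12 a(E)t^2 + b(E)t + \chi(E), \qquad a(E) \in \mathbf{Z}, \quad b(E) \in \frac 12 \mathbf{Z}.
\]
A sheaf of dimension $1$ with proper support has $a = 0$ and $b > 0$.
The {\em null category} $\cN$ consists of the objects $E \in D^b(\coh(Y))$ such that $Rf_*E = 0$.

We will use the tilting of Happel-Reiten-Smal{\o} \cite{HRS} twice.
If $(\cT,\cF)$ is a torsion pair in the heart of a bounded t-structure, then the objects with $\cH^0 \in \cT$, $\cH^{-1} \in \cF$
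and no other cohomology form the heart $\langle \cF[1], \cT \rangle$ of a bounded t-structure.

\vskip 1pc

Let $\cT \subset \coh(Y)$ consist of the sheaves $T$ such that $b(Q) > 0$ for every non-zero quotient $Q$ of $T$
which has proper support and pure dimension $2$.
If $T \in \cT$, then every quotient of $T$ with proper support has $b \ge 0$, with equality only if it has finite support.
It follows that $\cT$ is closed under quotients and extensions.
Since $\coh(Y)$ is Noetherian, $\cT$ and $\cF = \{F \mid \Hom(\cT,F) = 0\}$ form a torsion pair.
Theorem~\ref{negativity} says that
\[
\cO_Y \in \cT.
\]
We put $\cA = \langle \cF[1], \cT \rangle$.

\begin{Prop}\label{first tilt}
(1) A non-zero sheaf $F \in \cF$ has proper support and pure dimension $2$, and $b(F) \le 0$.

(2) If $A \in \cA$, then $H^i(Y,A) = 0$ for $i \ne 0,1$.

(3) If $A \in \cA$ has proper support, then $b(A) \ge 0$.
If $b(A) = 0$, then $\cH^0(A)$ has finite support and $a(A) \le 0$.
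If $b(A) = a(A) = 0$, then $A$ is a sheaf with finite support.

(4) $\cA$ is Noetherian.
\end{Prop}

\begin{proof}
(1) We have $H^0(Y,F) = 0$ because $\cO_Y \in \cT$.
Since $X$ is affine, $F$ is supported on the exceptional locus.
A sheaf supported on an irreducible subvariety of the exceptional locus belongs to $\cT$, unless the subvariety is a proper surface.
Therefore all associated points of $F$ are generic points of proper surfaces.

Suppose that $b(F) > 0$, and take such an $F \in \cF$ with minimal $a(F)$.
Since $F \not\in \cT$, it has a non-zero quotient $Q$ of pure dimension $2$ with $b(Q) \le 0$.
The kernel belongs to $\cF$, and has positive $b$ and smaller $a$, a contradiction.

\vskip 1pc

(2) The fibers have dimension at most $2$, and $H^0(Y,F) = 0$ for $F \in \cF$.
So it is sufficient to prove that $H^2(Y,T) = 0$ for $T \in \cT$.
Otherwise Lemma~\ref{duality} and Theorem~\ref{negativity} give a quotient $Q$ of $T$ with $b(Q) \le -b(\cO_Z) < 0$,
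a contradiction.

\vskip 1pc

(3) We have $b(A) = b(\cH^0(A)) - b(\cH^{-1}(A))$, where $b(\cH^0(A)) \ge 0 \ge b(\cH^{-1}(A))$.
If $b(A) = 0$, then $\cH^0(A)$ has finite support and $a(A) = -a(\cH^{-1}(A))$.
The assertions follow from (1).

\vskip 1pc

(4) Let $A_0 \to A_1 \to \cdots$ be a sequence of epimorphisms in $\cA$, and let $N_i$ be the kernel of $A_i \to A_{i+1}$.
The maps $\cH^0(A_i) \to \cH^0(A_{i+1})$ are surjective, so we may assume that they are isomorphisms.
Writing $F_i = \cH^{-1}(A_i)$, we have exact sequences
\[
0 \to \cH^{-1}(N_i) \to F_i \to F_{i+1} \to \cH^0(N_i) \to 0.
\]
Thus $N_i$ has proper support and $b(F_{i+1}) = b(F_i) + b(N_i)$.
The numbers $b(F_i) \in \frac 12 \mathbf{Z}$ are non-decreasing and non-positive.
Hence $b(N_i) = 0$ for large $i$, and then $\cH^0(N_i)$ has finite support.
Now $a(F_{i+1}) = a(F_i) - a(\cH^{-1}(N_i))$, so that $\cH^{-1}(N_i) = 0$ for large $i$.

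We are left with an ascending chain $F_i \subset F_{i+1} \subset \cdots$ of sheaves of pure dimension $2$ with quotients of finite length.
These inclusions induce isomorphisms of the duals.
Hence the chain lies in the coherent sheaf $F_i^{\vee\vee}$, and it is stationary.
\end{proof}

By (2), the category $\cA$ behaves like the category of sheaves for a morphism with $1$-dimensional fibers.
Let $\cT' \subset \cA$ consist of the quotients in $\cA$ of the objects $\cO_Y^{\oplus N}$, and let
$\cF' = \{A \in \cA \mid H^0(Y,A) = 0\}$.

\begin{Lem}\label{second tilt}
$(\cT',\cF')$ is a torsion pair in $\cA$, and $H^1(Y,T) = 0$ for $T \in \cT'$.
\end{Lem}

\begin{proof}
Clearly $\Hom(\cT',\cF') = 0$.
The functor $H^1(Y,\bullet)$ is right exact on $\cA$ and vanishes on $\cO_Y$, hence on $\cT'$.
For $A \in \cA$, finitely many generators of the $R$-module $H^0(Y,A)$ define a morphism $\cO_Y^{\oplus N} \to A$.
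Its image $A' \in \cT'$ satisfies $H^0(Y,A') = H^0(Y,A)$ and $H^1(Y,A') = 0$.
Therefore $A/A' \in \cF'$.
\end{proof}

We define the category of {\em perverse coherent sheaves} by
\[
\Perv(Y/X) = \langle \cF'[1], \cT' \rangle.
\]
It may depend on $L$.
If all fibers have dimension at most $1$, then $\cA = \coh(Y)$, and this is the category ${}^{-1}\Perv(Y/X)$ of
\cite{Bridgeland} and \cite{VdBergh}.
An object is {\em point-like} if it has proper support and its Hilbert polynomial is the constant $1$.
Following \cite{Bridgeland}, a {\em perverse point sheaf} is a point-like quotient of $\cO_Y$ in $\Perv(Y/X)$.

\begin{Thm}\label{perverse}
(1) $\Perv(Y/X)$ is the heart of a bounded t-structure on $D^b(\coh(Y))$ for which $Rf_*$ is t-exact, and $\cO_Y$ is a projective object.
We have $\cN \cap \Perv(Y/X) = (\cN \cap \cA)[1]$.

(2) $\Perv(Y/X)$ is Noetherian.

(3) The point-like objects of $\Perv(Y/X)$ which have no non-zero subobjects in $\cN$ are exactly
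the structure sheaves $\cO_y$ of the closed points $y \in Y$.

(4) Every non-zero morphism between perverse point sheaves is an isomorphism.
\end{Thm}

\begin{proof}
For $E \in \Perv(Y/X)$, we have an exact sequence in $\Perv(Y/X)$
\begin{equation}\label{FT}
0 \to F[1] \to E \to T \to 0,
\end{equation}
where $F \in \cF'$ and $T \in \cT'$ are the cohomology objects of $E$ with respect to $\cA$.

(1) By Proposition~\ref{first tilt} (2) and Lemma~\ref{second tilt}, both $Rf_*F[1]$ and $Rf_*T$ are sheaves.
Thus $Rf_*$ is t-exact.
Hence $\Hom(\cO_Y,\bullet)$ is exact on $\Perv(Y/X)$, and $\cO_Y \in \cT'$ is projective.
If $E \in \cN$, then $H^0(Y,T) = 0$, so that $T = 0$ and $E = F[1]$.
Conversely $\cN \cap \cA \subset \cF'$.

\vskip 1pc

(2) Let $E \to E_1 \to E_2 \to \cdots$ be a sequence of epimorphisms.
Since $R$ is Noetherian, we may assume that they induce isomorphisms on $H^0(Y,\bullet)$.
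By (1), the kernel of $E \to E_i$ has the form $N_i[1]$ with $N_i \in \cN \cap \cA$.
Taking cohomology with respect to $\cA$, we see that the $N_i$ form an ascending chain of subobjects of $F$ in $\cA$.
It is stationary by Proposition~\ref{first tilt} (4).

\vskip 1pc

(3) Let $I_y$ be the ideal sheaf of $y$.
If $Q$ is a quotient of $I_y$ with proper support and pure dimension $2$, then there is a subscheme $Z$ with an exact sequence
$0 \to Q \to \cO_Z \to \cO_y \to 0$.
Hence $b(Q) = b(\cO_Z) > 0$, and $I_y \in \cT$.
Thus $\cO_Y \to \cO_y$ is an epimorphism in $\cA$, and $\cO_y \in \cT'$.
It has no non-zero subobject in $\cN$, because $\Hom(\cA[1],\cA) = 0$.

Conversely, let $E$ be point-like without non-zero subobjects in $\cN$.
By (\ref{FT}), we have $h^1(F) + h^0(T) = \chi(E) = 1$.
If $T = 0$, then $F \in \cA$ has Hilbert polynomial $-1$, which is impossible by Proposition~\ref{first tilt} (3).
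Hence $T \ne 0$ and $h^0(T) = 1$.
Then $F \in \cN$, so that $F = 0$.
Now $E \in \cA$ is a sheaf of length $1$ by Proposition~\ref{first tilt} (3).

\vskip 1pc

(4) Let $u: E \to E'$ be a non-zero morphism of perverse point sheaves.
The composition $\cO_Y \to E \to E'$ is non-zero and $h^0(E') = 1$, so that $u$ is an epimorphism.
Its kernel has proper support and Hilbert polynomial $0$.
By (1) it belongs to $(\cN \cap \cA)[1]$, and it vanishes by Proposition~\ref{first tilt} (3).
\end{proof}

Let $\cN_c \subset \cN$ be the subcategory of objects with proper support.
It is the whole of $\cN$ if the exceptional locus is contracted to points.

\begin{Thm}\label{stability}
The heart $\cN_c \cap \cA$ and the central charge
\[
\zeta(E) = a(E) + \sqrt{-1}\, b(E)
\]
define a locally finite stability condition on $\cN_c$ in the sense of \cite{Bridgeland2}.
\end{Thm}

\begin{proof}
Since $Rf_*$ is t-exact, the perverse t-structure restricts to $\cN$.
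An object has proper support if and only if an ideal of finite colength in $R$ acts on it by zero.
This property passes to cohomology objects, subobjects and quotients.
Thus $(\cN_c \cap \cA)[1]$ is the heart of a bounded t-structure on $\cN_c$.
It is a Serre subcategory of $\Perv(Y/X)$, hence is Noetherian.

Let $E \in \cN_c \cap \cA$ be non-zero.
Then $E$ is not a sheaf with finite support, because $\chi(E) = 0$.
By Proposition~\ref{first tilt} (3), either $b(E) > 0$, or $b(E) = 0$ and $a(E) < 0$.
So $\zeta$ is a stability function.
A stability function on a Noetherian abelian category has Harder-Narasimhan filtrations if its imaginary part has discrete image
(\cite{MS}~Proposition 4.10).
Here the image of $\zeta$ lies in the lattice $\mathbf{Z} + \frac 12 \sqrt{-1}\,\mathbf{Z}$.
This gives the Harder-Narasimhan property, and also the local finiteness.
\end{proof}

\begin{Rem}
(1) Finitely many pairwise non-isomorphic stable objects $s_i$ of the same phase satisfy $\dim \Hom(s_i,s_j) = \delta_{ij}$.
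They form a simple collection, which is the input of the multi-pointed NC deformation theory used in \cite{Kawamata}.

(2) If one asks only for the t-exactness of $Rf_*$, then one can replace $\cT$ by the class of sheaves with $R^2f_* = 0$.
The negativity theorem is what allows us to use a numerical torsion pair.
It is used in this way for Theorem~\ref{perverse} (2)--(4) and Theorem~\ref{stability}.
\end{Rem}

%%%%%%%%%%%%%%%%%%%%%%
\section{Example: normal bundles of exceptional subvarieties}

The subschemes of the first infinitesimal neighborhood already give restrictions on normal bundles.

\begin{Cor}\label{normal}
Let $f: Y \to X$ be projective and generically finite, let $L$ be $f$-ample, and let $S$ be a smooth subvariety of dimension $m \ge 1$
in a closed fiber of dimension $m$.
For a locally free sheaf $V$ on $S$, put $\deg_L V = (c_1(V) \cdot L^{m-1})$.
Then every locally free quotient $Q$ of $N_{S/Y}^*$ of rank $r \ge 0$ satisfies
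\[
(r+1) \deg_L N_{S/Y}^* + 2 \deg_L Q > 0.
\]
\end{Cor}

\begin{proof}
By the Riemann-Roch theorem on $S$ and the adjunction formula,
\[
e(\cO_S) = \frac 12 \deg_L N_{S/Y}^*, \qquad e(Q) = r\,e(\cO_S) + \deg_L Q.
\]
The kernel of $I_S \to Q$ defines a subscheme $Z$ with $e(\cO_Z) = e(\cO_S) + e(Q)$, and we apply Theorem~\ref{negativity}.
\end{proof}

Let $n = 3$, $S \cong \mathbf{P}^1$ and $N_{S/Y} \cong \cO(\alpha) \oplus \cO(\beta)$ with $\alpha \ge \beta$.
For $Q = \cO(-\alpha)$ we obtain $2\alpha + \beta < 0$, which is the inequality known from \cite{Nakayama} and \cite{Ando}.
If $(K_Y \cdot S) = 0$, then $\alpha + \beta = -2$, and we recover Laufer's list $(-1,-1)$, $(0,-2)$, $(1,-3)$ (\cite{Laufer}).

%%%%%%%%%%%%%%%%%%%%%%
\section{Example: a crepant resolution without tilting generators}

Let $k = \mathbf{C}$, and let $X \subset \mathbf{A}^4$ be the hypersurface
\[
x^3 + y^3 + z^3 + w^4 = 0.
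\]
Let $f: Y \to X$ be the blowup at the origin.
Up to permutations of $x,y,z$, its affine charts are
\[
x^3+y^3+z^3+w = 0 \qquad \text{and} \qquad 1+y^3+z^3+xw^4 = 0.
\]
They are smooth.
The morphism $f$ is crepant because $X$ has multiplicity $3$ at the origin.
The exceptional divisor is the projective cone over a smooth plane cubic curve.

The completion of $X$ at the origin has no NC crepant resolution by Dao \cite{Dao}.
The endomorphism algebra of a tilting generator would be such a resolution.
Thus $Y$ has no tilting generator, and the definitions of perverse coherent sheaves in
\cite{Bridgeland}, \cite{VdBergh}, \cite{TU} and \cite{Kawamata} do not apply.
On the other hand, $f$ satisfies the hypotheses of \S 5.
We obtain a Noetherian category $\Perv(Y/X)$ from Theorem~\ref{perverse}.
Since the singularity is isolated, Theorem~\ref{stability} gives a stability condition on the whole null category.

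%%%%%%%%%%%%%%%%%%%%%%
\end{document}
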